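# The sharp threshold for simple spectrum of sparse random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the adjacency matrix of $G(n,p)$ has simple spectrum with high probability if and only if $n\min(p,1-p)-\log n\to\infty$. For $p\le n^{-1/2-\kappa}$, the probability of a multiple eigenvalue is asymptotic to the probability of two zero rows. Our upper bound allows any entry distribution, with no moment assumption, and any deterministic symmetric shift.

## 1. Introduction

### Previous results

A real symmetric matrix has *simple spectrum* if it has no multiple eigenvalue. Tao and Vu [13] proved that dense random symmetric matrices have simple spectrum with high probability. Nguyen, Tao and Vu [11] improved the probability bound. For a fixed subgaussian entry distribution, Campos, Jenssen, Michelen and Sahasrabudhe [2] obtained failure probability $e^{-cn}$.

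In the sparse model the entries are $\delta_{ij}\xi_{ij}$, with $\delta_{ij}$ Bernoulli$(p)$ and $\xi_{ij}$ centered, subgaussian and of variance one.

- Luh and Vu [10] obtained failure probability $\exp(-(np)^{1/128})$ for $p\ge n^{-1+\delta}$, and also treated $G(n,p)$. They conjectured that the threshold has order $\log n/n$.
- Lopatto and Luh [9] obtained failure probability $\exp(-\frac12(np)^{1/(7+\varepsilon)})$ for $np\ge C\log^{7+\varepsilon}n$, and likewise treated $G(n,p)$. They suggested that the optimal bound is $e^{-cnp}$. To my knowledge this is the best previous result covering sparse discrete entries.
- Shimura [12] treated the window $np=\log n+O(1)$ when the nonzero entries have a continuous law. Simplicity then depends almost surely only on the zero pattern. This does not cover graphs or discrete weights.

For the related problem of singularity, see [1, 4, 8].

### New results

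For a random variable or vector $Z$, put $Q(Z)=\sup_z\mathbb P(Z=z)$. Throughout,
$$M=F+W,$$
where $F$ is a deterministic real symmetric $n\times n$ matrix. The matrix $W$ is symmetric with zero diagonal, and its entries above the diagonal are independent copies of a real random variable $\zeta$. Both $F$ and $\zeta$ may depend arbitrarily on $n$. A random diagonal independent of $W$ can be absorbed into $F$ by conditioning.

**Theorem 1.** *There is an absolute constant $C$ such that, for every $\kappa>0$ and $n\ge n_0(\kappa)$, if $Q(\zeta)\le 1-p$ then*
$$\mathbb P(M\text{ has a multiple eigenvalue})\le Cn^2e^{-2np}+\exp(-n^{1/2-\kappa}).$$

**Theorem 2.** *Fix $\kappa>0$, let $p\le n^{-1/2-\kappa}$, and put $\nu=ne^{-np}$.*

*(a) Suppose $\mathbb P(\zeta\ne0)=p$. Let $M$ be either $W$, or $W$ plus an independent diagonal of independent copies of $\zeta$. Then*
$$\mathbb P(M\text{ has a multiple eigenvalue})=(1+o(1))\,\mathbb P(\operatorname{Poisson}(\nu)\ge2).$$
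*This includes the adjacency matrix of $G(n,p)$.*

*(b) For the adjacency matrix of $G(n,1-p)$, this probability is $(1+o(1))\,\mathbb P(\operatorname{Poisson}(\nu)\ge3)$.*

It follows at once that **$G(n,p)$ has simple spectrum with probability $1-o(1)$ if and only if $n\min(p,1-p)-\log n\to\infty$.** If $np=\log n+c$, the probability of simple spectrum tends to $e^{-e^{-c}}(1+e^{-c})$. When $\nu\to0$, the failure probability in (a) is $(\frac12+o(1))n^2e^{-2np}$.

In the Luh–Vu model, $Q(\delta_{ij}\xi_{ij})\le1-cp$ with $c=1-Q(\xi_{ij})>0$. So the theorems prove the threshold conjecture of [10]. They improve the simple-spectrum bounds of [9, 10] for all $p$, and give the bound $e^{-cnp}$ proposed in [9] for $C\log n\le np\le n^{1/2-\kappa}$.

We do not obtain lower bounds on eigenvalue gaps. For $np\gg\sqrt n$ our probability bound is presumably not optimal, and in the dense subgaussian case [2] is stronger.

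### Method

As in [13], we delete a row and show that it is unlikely to be orthogonal to an eigenvector of the minor. The main task is to rule out eigenvectors with arithmetic structure.

For this we adapt the comparison with sparser random vectors of Kahn, Komlós and Szemerédi [6]. Structure is measured on blocks of coordinates, in the spirit of Vershynin's regularized LCD [14]. The usual way to handle symmetry is to discard rows until the rest are independent, which is too wasteful here. We instead use Finner's inequality, which costs only $O(n/d)$ rows, where $d=\min(np,n^{1/2-\kappa})$. The final step uses the decoupling of Costello, Tao and Vu [3].

## 2. Conventions and tools

Fix $\kappa\in(0,1/4)$ and $K\ge1$. We may subtract a most likely value from $\zeta$, adjust $F$ accordingly, and increase $p$. Thus in Sections 2–5 we assume
$$\mathbb P(\zeta=0)=Q(\zeta)=1-p,\qquad\text{and also}\qquad \nu:=ne^{-np}\le K.$$
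Put
$$d=\min(np,\,n^{1/2-\kappa}).$$
We take $n$ large, so $d\ge\frac12\log n$. All estimates are uniform in $F$, $\zeta$ and the vector $y$ below. They may depend on the fixed parameters $\kappa,K,A,\delta$.

An event is *negligible* if its probability is $e^{-\omega(d)}$. A union of polynomially many uniformly negligible events is negligible.

Let $G\sim G(n,p)$ be the graph of nonzero entries of $W$. We write $M_S$ for a principal submatrix and $M_{i,S}$ for part of a row. The support of a subspace is the union of the supports of its vectors. A subspace is *wide* if its support has more than $d/30$ elements, and *narrow* otherwise.

Fix a deterministic $y\in\mathbb R^n$. A *solution space* is an eigenspace of $M$ or the space $\{x:Mx\in\mathbb Ry\}$.

We use two published inequalities.

**Kesten's inequality** [7], in its form for atoms, says that independent real random variables satisfy
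$$Q\Big(\sum_iX_i\Big)\le\frac{C_0\max_iQ(X_i)}{\sqrt{\sum_i(1-Q(X_i))}},\tag{1}$$
with $C_0$ absolute. Hence, for independent copies $\zeta_j$ of $\zeta$ and nonzero $v_1,\dots,v_s$,
$$Q\Big(\sum_j\zeta_jv_j\Big)\le\frac{C_0}{\sqrt{sp}},\qquad\text{and}\qquad Q\Big(\sum_j\zeta_jv_j\Big)\le1-c_0\ \text{ if } sp\ge\tfrac14,\tag{2}$$
with $c_0>0$ absolute. For the second bound, apply the first to a sum of $m$ independent copies. This gives $Q^m\le2C_0/\sqrt m\le 1/2$ for a suitable absolute $m$.

**Finner's inequality** [5] concerns a product probability space. If $f_l$ depends only on the coordinates in $I_l$, and $q_l\ge1$ satisfy $\sum_{l:\,i\in I_l}1/q_l\le1$ for every $i$, then $\int\prod_l|f_l|\le\prod_l\|f_l\|_{q_l}$.

For a random vector $Z$, let $Z^{[m]}=\sum_{j=1}^m(Z_j-Z_j')$, where all $Z_j,Z_j'$ are independent copies of $Z$. By Cauchy–Schwarz, $Q(Z^{[m]})=\mathbb P(Z^{[m]}=0)$.

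**Lemma 3.** *Let $Z_l$ be finitely many independent random vectors in $\mathbb R^r$, with $Z_l$ supported on the coordinate set $I_l$. Let $q_l$ be positive even integers with $\sum_{l:\,i\in I_l}1/q_l\le1$ for each $i$. Then*
$$Q\Big(\sum_lZ_l\Big)\le\prod_l\mathbb P\big(Z_l^{[q_l/2]}=0\big)^{1/q_l}.$$

*Proof.* If $Z$ has characteristic function $\phi$, then $\mathbb P(Z=z)$ is the limit, as $T\to\infty$, of the average of $e^{-i\theta\cdot z}\phi(\theta)$ over $[-T,T]^r$. The characteristic function $\phi_l$ of $Z_l$ depends only on the coordinates in $I_l$, and $|\phi_l|^{q_l}$ is the characteristic function of $Z_l^{[q_l/2]}$. Apply Finner's inequality on the cube and let $T\to\infty$. ∎

## 3. Supports of solutions

**Lemma 4.** *Fix $\delta\in(0,1)$. For $1\le s\le(1-\delta)n$, let $\pi_s$ be the probability that some solution space contains a vector with exactly $s$ nonzero coordinates. Then*
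$$\pi_s\le 3(15\nu)^s/s!+e^{-\sqrt n/3}.$$
*In particular, outside a negligible event, every wide solution space has support larger than $(1-\delta)n$.*

*Proof.* Fix a support $S$ of size $s$ and reveal $M_S$. The *starting spaces* are the eigenspaces of $M_S$ and the space $\{(x,\alpha)\in\mathbb R^S\times\mathbb R:M_Sx=\alpha y_S\}$. They satisfy $\sum_V2^{\dim V}\le3\cdot2^s$.

Take a starting space and reveal the independent vectors $W_{i,S}$, $i\notin S$, one at a time. At each step, intersect the current space $V$ with the equation $M_{i,S}x=0$, or $M_{i,S}x=\alpha y_i$ for the last starting space. Call $V$ *alive* if it contains an element with $x_j\ne0$ for all $j\in S$. A solution with support $S$ requires some starting space to stay alive for all $n-s$ steps. Put $\Phi(V)=2^{\dim V}\mathbf 1_{\{V\text{ alive}\}}$.

*Case 1: $sp\le1/4$.* Let $\theta=sp(1-p)^{s-1}\le 1/4$. We claim that each step multiplies $\Phi$ by at most $1-\theta$ in conditional expectation. Consider the equation that would result from $W_{i,S}=0$.

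- Suppose it holds identically on $V$. With probability $\theta$, the vector $W_{i,S}$ has exactly one nonzero entry, and then the space dies.
- Otherwise, the dimension drops with probability at least $(1-p)^s\ge3/4$. The factor is then at most $5/8\le1-\theta$.

This proves the claim. Since $\theta(n-s)\ge snp(1-2sp)$,
$$\pi_s\le3\binom ns2^se^{-snp(1-2sp)}.$$
If $snp^2\le1$, this is at most $3(2e^2\nu)^s/s!$. Otherwise $n/s<(np)^2$ and $snp>\sqrt n$, so
$$\pi_s\le3\big(2e(np)^2e^{-np/2}\big)^s\le e^{-snp/3}\le e^{-\sqrt n/3}.$$

*Case 2: $sp>1/4$ and $s\le\eta n$, with $\eta$ a small absolute constant.* By (2), the dimension of an alive space drops with probability at least $c_0$ at each step. Hence
$$\pi_s\le3\binom ns2^s(1-c_0/2)^{n-s}=e^{-\Omega(n)}.$$

*Case 3: $s>\eta n$.* Put $t=\lceil\delta n/4\rceil$. Suppose some $M_S$ has an eigenvalue $\lambda$ of multiplicity greater than $t$. Choose $U\subset S$ with $M_U-\lambda$ invertible and $|U|=\operatorname{rank}(M_S-\lambda)$. Choose $R\subset S\setminus U$ of size $t$. By interlacing, $\lambda$ is an eigenvalue of $M_{S\setminus R}$. Also
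$$M_R-\lambda=M_{R,U}(M_U-\lambda)^{-1}M_{U,R}.$$
So, given $S,U,R$ and the entries outside $R\times R$, the matrix $M_R$ has at most $n$ possible values. The probability of such a multiplicity is therefore at most $4^nn(1-p)^{\binom t2}=e^{-\omega(n)}$.

A starting space of dimension at most $t+1$ can stay alive only if at least $\delta n/2$ steps leave its dimension unchanged. By (2), this has probability at most $2^n(C_0/\sqrt{\eta np})^{\delta n/2}=e^{-\omega(n)}$. A union bound over $S$ and the starting spaces finishes this case.

The last assertion follows by summing over $s>d/30$, since each subspace contains a vector with the same support as the subspace. ∎

## 4. Wide solution spaces are unstructured

Fix $A\ge1$ and set
$$b_1=\lfloor n^{1/2-\kappa/2}\rfloor,\qquad b_2=\lfloor n^{\kappa/2}\rfloor,\qquad b=b_1b_2\le\sqrt n,\qquad k=\Big\lceil\frac{10Ad}{\kappa\log n}\Big\rceil.$$
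Note that $k=O(d/\log n)$. A *block* is any $b$-element subset of $[n]$. For a block $B$, let $\chi_B\in\mathbb R^B\subset\mathbb R^n$ be a vector of $b$ independent copies of $\zeta$, conditioned to be a nonzero vector.

### Two preliminary estimates

**Lemma 5.** $\mathbb P(\chi_B^{[k]}=0)\le e^{-2Ad}$.

*Proof.* It suffices to bound $Q(\chi_1+\dots+\chi_k)$ for independent copies $\chi_l$ of $\chi_B$. We may assume $p<1$, since otherwise there are no atoms.

Split $B$ into $b_1$ cells of size $b_2$. A vector of $b_2$ independent copies of $\zeta$ takes any given nonzero value with probability at most $p(1-p)^{b_2-1}$. It is nonzero with probability at least $b_2p(1-p)^{b_2-1}$. Conditioned to be nonzero, it therefore has $Q\le1/b_2$.

Reveal the cells on which each $\chi_l$ is nonzero. If at least $k/2$ distinct cells occur, then conditional independence across cells gives $Q\le b_2^{-k/2}$ for the sum.

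To bound the other case, choose for each $l$ one of its nonzero cells uniformly at random. These choices are independent and uniform among the $b_1$ cells. If fewer than $k/2$ cells occur, more than $k/2$ choices repeat an earlier one. This has probability at most $2^k(k/b_1)^{k/2}$. Since $k\le n^{1/2-\kappa}$,
$$Q(\chi_1+\dots+\chi_k)\le b_2^{-k/2}+(4k/b_1)^{k/2}\le n^{-\kappa k/5}\le e^{-2Ad}.\qquad∎$$

**Lemma 6.** *There is $C_1=C_1(\kappa)$ such that the following event $\mathcal P$ has probability at least $1-e^{-n}$. For every family of disjoint blocks whose union $U$ satisfies $\mu:=d|U|/n\ge2$, all but at most $C_1n/\mu$ vertices outside $U$ have neighbors in at least $\mu/10$ of these blocks.*

*Proof.* The property is increasing, so we may assume $G\sim G(n,d/n)$. Put $m=\lceil\mu/2\rceil\le\mu$. An exceptional vertex either

1. has fewer than $\mu/2$ neighbors in $U$, or
2. has $m$ neighbors in $U$ that lie in at most $m/5$ blocks.

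The first event depends on the family only through $U$. By Chernoff's bound it has probability at most $e^{-\mu/8}$.

For the second, note that in an ordered $m$-tuple meeting at most $m/5$ blocks, at least $4m/5$ entries lie in a block met earlier. There are at most $2^m|U|^m(mb/|U|)^{4m/5}$ such tuples, and $mb/|U|\le db/n\le n^{-\kappa}$. So the second event has probability at most
$$\frac{(2\mu)^m}{m!}\,n^{-4\kappa m/5}\le n^{-\kappa\mu/4}.$$

Events for distinct vertices outside $U$ are independent. There are at most $2^n$ sets $U$ and $n^n$ families. The probability that some family has at least $C_1n/(2\mu)$ vertices of one kind is thus at most
$$4^ne^{-C_1n/16}+(2n)^nn^{-\kappa C_1n/8}.$$
This is at most $e^{-n}$ for large $C_1$. ∎

### The structure theorem

For a subspace $E\subset\mathbb R^n$, a block $B$ and $b\le m\le n$, define
$$\rho_E(B)=\mathbb P(\chi_B^{[k]}\perp E),\qquad h_E(B)=\lfloor-\log\rho_E(B)\rfloor,\qquad c_E(m)=\min_{|S|=m}\ \max_{B\subset S}h_E(B).$$
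The value $\infty$ is allowed. The function $c_E$ is nondecreasing, and every set of size at least $m$ contains a block with $h_E(B)\ge c_E(m)$.

Call $v\in E$ *generic* if it has the same support as $E$ and $\mathbb P(\chi_B^{[k]}\cdot v=0)=\rho_E(B)$ for every block $B$. By Fubini's theorem, Lebesgue-almost every $v\in E$ is generic.

**Proposition 7.** *Fix $\delta\in(0,1)$. With probability at least $1-2e^{-n}$, every solution space $E$ with $|\operatorname{supp}E|\ge(1-\delta/4)n$ satisfies $c_E(\lfloor\delta n\rfloor)>Ad$.*

*Proof.* Call a subspace *bad* if it satisfies the support condition but $c_E(\lfloor\delta n\rfloor)\le Ad$. Step 1 sorts bad subspaces into $e^{O(n)}$ types. Steps 2 and 3 bound the probability that a fixed subspace $V$ contains a solution space of a given type. Step 4 constructs a random $V$ that contains any given subspace of that type with much larger probability.

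**Step 1: types.** Put
$$m_0=\lfloor\delta n/3\rfloor,\qquad\varepsilon=\frac{\sqrt{\log\log n}}{\log n},\qquad\ell=\lceil\varepsilon n\rceil.$$
For bad $E$, the numbers
$$a_j=c_E(2m_0+j\ell)-c_E(m_0)+1,\qquad0\le j\le\lfloor m_0/\ell\rfloor,$$
lie in $[1,Ad+1]$. Since $\lfloor m_0/\ell\rfloor\log(1/\varepsilon)=\omega(\log n)$, some $j$ satisfies $a_{j+1}\le\varepsilon^{-1/2}a_j$.

Set $m_1=2m_0+j\ell$ and $m_2=m_1+\ell$. Put $h_a=c_E(m_a)$ for $a=0,1,2$, and $\Delta=h_1-h_0$. Then
$$0\le h_0\le h_1\le h_2\le Ad,\qquad\ell(h_2-h_1)\le2\sqrt\varepsilon\,n(\Delta+1).\tag{3}$$
Choose sets $S_a$ of size $m_a$ such that
$$c_E(m_a)=\max_{B\subset S_a}h_E(B)=h_a\qquad(a=0,1,2).\tag{4}$$

A *type* is a tuple $\tau=(S_a,h_a)_{a=0,1,2}$ arising in this way. A bad subspace *has type* $\tau$ if it satisfies (4). There are at most $8^n(Ad+1)^3$ types. By Lemma 6, it suffices to prove, uniformly in $\tau$, that
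$$\mathbb P(\mathcal P\text{ holds and some solution space has type }\tau)=e^{-\omega(n)}.\tag{5}$$
Fix $\tau$ and put $r=m_2-b\ge\delta n/2$.

**Step 2: one vector.** Fix $E$ of type $\tau$, a generic $v\in E$, a set $R$ of size $r$, and $z\in\mathbb R^R$. Let $\mathcal P_R\supset\mathcal P$ be the event that the assertion of Lemma 6 holds for blocks and vertices inside $R$. It depends only on $W_R$. We claim that
$$\mathbb P(\mathcal P_R,\ W_Rv_R=z)\le\exp\big(-rh_1+o(n)\Delta-\omega(n)\big).\tag{6}$$

If $h_1=0$, choose $R'\subset R\cap\operatorname{supp}v$ of size $\lceil\delta n/8\rceil$. Condition on all entries except those between $R'$ and $R\setminus R'$. The equations indexed by $R\setminus R'$ are then independent, and each has probability $o(1)$ by (2). This proves (6) in that case. Assume from now on that $h_1\ge1$.

*Choosing blocks.* Let $L_1=\lfloor(\ell-b)/(3b)\rfloor$ and $L_0=\lfloor m_0/(3b)\rfloor$. Greedily remove from $R$ first $3L_1$ blocks with $h_E\ge h_1$, called *tier 1*, and then $3L_0$ blocks with $h_E\ge h_0$, called *tier 0*. This is possible by (4), since at least $m_1$ elements remain throughout the first phase and at least $m_0$ throughout the second.

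Put $\mu_a=dL_ab/n$, so that $\mu_1\sim\varepsilon d/3$ and $\mu_0\sim\delta d/9$. Let $q_1$ be the largest even integer at most $\mu_1/10$. Let $q_0$ be the largest multiple of $q_1$ that is at most $\mu_0/10$. Then $q_a\sim\mu_a/10$. Since $\varepsilon\log n\to\infty$, we also have $q_1/k\to\infty$. For a block $B$ of tier $a$, write $q_B=q_a$ and call $1/q_B$ its *weight*.

Color the blocks with $\mathbb Z/3\mathbb Z$, using each color $L_a$ times in tier $a$. Each vertex gets the color of its block, and the remaining vertices of $R$ get color $0$. Call $(i,B)$ *admissible* if the color of $B$ is the color of $i$ plus one. Distinct admissible pairs involve disjoint sets of entries $W_{i,B}$, even after accounting for symmetry.

Call $B$ *active for $i$* if $(i,B)$ is admissible and $W_{i,B}\ne0$. Condition on which pairs are active. The vectors $W_{i,B}$ of active pairs are then independent, with the laws of the corresponding $\chi_B$. We need only consider patterns compatible with $\mathcal P_R$. For these, all but $3C_1n/\mu_a$ vertices of $R$ have at least $q_a$ active blocks of tier $a$.

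*Selecting pairs.* Each vertex $i$ with at least $q_0$ active blocks of tier 0 selects blocks as follows.

- If it has at least $q_1$ active blocks of tier 1, it selects $q_1-1$ of them.
- In either case, it then selects active blocks of tier 0 until the selected blocks, together with the block containing $i$ if there is one, have total weight exactly $1$.

This is possible because $q_1$ divides $q_0$. Other vertices select nothing. Let $I_B$ be the set of vertices that select $B$. Since $\sum_Bb/q_B=O(n/d)$,
$$\sigma:=\sum_B\frac{|I_B|}{q_B}\ge r-O(n/d),\qquad\sigma_1:=\sum_{B\text{ of tier }1}\frac{|I_B|}{q_B}\ge r-o(n).\tag{7}$$

*Applying Lemma 3.* Condition also on all entries outside the selected pairs. Then $W_Rv_R$ is a constant plus the sum of the independent vectors
$$Z_B=\sum_{i\in I_B}\big((W_{i,B}\cdot v)\,e_i+v_iW_{i,B}\big),$$
where $W_{i,B}$ is regarded as a vector supported on $B$. The vector $Z_B$ is supported on the disjoint union $I_B\cup B$. By the selection rule, Lemma 3 applies with exponents $q_B$.

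The coordinates of $Z_B$ in $I_B$ are independent copies of $\chi_B\cdot v$. Keeping only these coordinates on the right side of Lemma 3 gives
$$Q\Big(\sum_BZ_B\Big)\le\prod_B\mathbb P\big(\chi_B^{[q_B/2]}\cdot v=0\big)^{|I_B|/q_B}.\tag{8}$$

In tier 0, the probability in (8) is at most $Q(\chi_B^{[k]}\cdot v)=\rho_E(B)\le e^{-h_0}$. In tier 1, apply (1) to $\lfloor q_1/(2k)\rfloor$ copies of $\chi_B^{[k]}\cdot v$, each with $Q\le e^{-h_1}\le1/e$. This bounds the probability by $e^{-h_1-g}$, where
$$g=\tfrac12\log(q_1/k)-O(1)\to\infty.$$
So (8) is at most $\exp(-\sigma h_0-\sigma_1(\Delta+g))$. Now (7) and $h_0\le Ad$ give (6).

**Step 3: one subspace.** Let $V\subset\mathbb R^n$ be a fixed subspace of dimension $n-r$. We claim that
$$\mathbb P(\mathcal P,\ V\text{ contains a solution space of type }\tau)\le\exp\big(-rh_1+o(n)\Delta-\omega(n)\big).\tag{9}$$

Suppose $E\subset V$ is the eigenspace of $\lambda$. Regard $(M-x)|_V$ as an $n\times(n-r)$ matrix over $\mathbb R(x)$. It has full column rank. Take a basis of its rows at $x=\lambda$. These rows remain independent over $\mathbb R(x)$, so they extend to a row basis over $\mathbb R(x)$, indexed by a set $T$ of size $n-r$. The corresponding determinant is a nonzero polynomial of degree at most $n$ that vanishes at $\lambda$. Moreover,
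$$E=\{u\in V:((M-\lambda)u)_T=0\}.$$
Thus the rows of $M$ in $T$ determine a list of at most $n$ candidates for $(\lambda,E)$.

Suppose instead that $0\ne E=\{u:Mu\in\mathbb Ry\}\subset V$. The system $Mu=\alpha y$ on $V\times\mathbb R$ has a nonzero solution, so its rank is at most $n-r$. Its solutions are therefore determined by some set $T$ of $n-r$ rows. This gives one further candidate.

Now fix $T$, put $R=[n]\setminus T$, and condition on the rows in $T$. This leaves $W_R$ unexposed. For each candidate of type $\tau$, choose a generic $v$ in it, together with the associated $\lambda$ or $\alpha$. The remaining equations have the form $W_Rv_R=z$ with $z$ already determined. Applying (6), with a union bound over at most $2^n(n+1)$ choices, proves (9).

**Step 4: a random subspace.** We generate vectors $\Gamma_1,\dots,\Gamma_r$ independently of $M$, by a procedure depending on the type but not on any particular $E$.

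At step $j$, let $a$ be the least index with $j\le m_a-b$. The images of the vectors $e_i$, $i\in S_a$, in the quotient by $\operatorname{span}(\Gamma_1,\dots,\Gamma_{j-1})$ have rank at least $b$. So there is a block $B\subset S_a$ with
$$\mathbb R^B\cap\operatorname{span}(\Gamma_1,\dots,\Gamma_{j-1})=\{0\}.$$
Take the lexicographically first such block, and let $\Gamma_j$ be a fresh copy of $\chi_B^{[k]}$. Put $V=\{\Gamma_1,\dots,\Gamma_r\}^\perp$. If every $\Gamma_j$ is nonzero, then $\dim V=n-r$.

Fix any $E$ of type $\tau$. By (4), Lemma 5 and $h_a\le Ad$,
$$\mathbb P(\Gamma_j\perp E,\ \Gamma_j\ne0\mid\Gamma_1,\dots,\Gamma_{j-1})\ge e^{-h_a-1}-e^{-2Ad}\ge e^{-h_a-2}.$$
Hence $\mathbb P(E\subset V,\ \dim V=n-r)\ge e^{-H-2r}$, where, using (3),
$$\begin{aligned}H&=(m_0-b)h_0+(m_1-m_0)h_1+\ell h_2\\&=rh_1-(m_0-b)\Delta+\ell(h_2-h_1)\\&\le rh_1-\delta n\Delta/4+n.\end{aligned}$$

Consider the joint event that $\mathcal P$ holds, $\dim V=n-r$, and $V$ contains a solution space of type $\tau$. Conditioning on $M$ shows that its probability is at least $e^{-H-2r}$ times the probability in (5). Conditioning on $V$ bounds it above by (9). So the probability in (5) is at most
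$$\exp\big(3n-\delta n\Delta/4+o(n)\Delta-\omega(n)\big)=e^{-\omega(n)}.\qquad∎$$

### Anticoncentration

Call $v\in\mathbb R^n$ *$A$-spread* if, for every $I\subset[n]$ and $x\in\mathbb R$, a vector $X\in\mathbb R^I$ of independent copies of $\zeta$ satisfies
$$\mathbb P\big(X\cdot v=x,\ |\operatorname{supp}X|\ge np/5\big)\le2e^{-Ad}.$$
The support condition is what allows this bound to be much smaller than $\mathbb P(X=0)$.

**Corollary 8.** *For each fixed $A\ge1$, outside a negligible event, every wide solution space contains an $A$-spread vector.*

*Proof.* Since $k\log n=O(d)$, we can fix $\delta>0$ so small that $n^{2k}(10e\delta)^{np/5}\le e^{-Ad}$. By Lemma 4 and Proposition 7, we may assume that each wide solution space $E$ has $c_E(\lfloor\delta n\rfloor)>Ad$. Let $v\in E$ be generic. Given $I$, greedily cover all but at most $\delta n$ of its elements by disjoint blocks with $\rho_E(B)\le e^{-Ad}$.

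Condition on the set of blocks on which $X$ is nonzero. If there are at least $2k$, condition on all coordinates outside $2k$ of them. Lemma 3 in dimension one, with all exponents equal to $2k$, bounds the conditional probability of $X\cdot v=x$ by $e^{-Ad}$.

Otherwise $\operatorname{supp}X$ lies in one of at most $n^{2k}$ sets of size at most $\delta n+2kb\le2\delta n$. Each of these contains at least $np/5$ nonzero coordinates of $X$ with probability at most $(10e\delta)^{np/5}$. The choice of $\delta$ completes the proof. ∎

## 5. Removing a row

Fix a partition $[n]=I_1\cup I_2$ into parts of sizes differing by at most one. Call a vertex *typical* if it has at least $np/5$ neighbors in each part.

If at least $n/2$ vertices are atypical, then for some $a$ there is a set $T$ of $\lceil n/10\rceil$ vertices that sends fewer than $|T|np/5$ edges to $I_a\setminus T$. This edge count is binomial with mean at least $|T|np/3$. Chernoff's bound and a union bound give probability $e^{-\Omega(n^2p)}$. Together with Lemma 4, this shows that outside a negligible event,
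$$\text{every wide eigenspace has a typical vertex in its support.}\tag{10}$$

For a vertex $i$, let $N$ be $M$ with row and column $i$ deleted. Let $X$ be column $i$ with its diagonal entry deleted. Then $N$ and $X$ are independent. Corollary 8 applies to $N$: replacing $n$ by $n-1$ lowers the thresholds $d/30$ and $np/5$, and otherwise only changes the arbitrary constants $A$ and $K$.

**Proposition 9.** *Outside a negligible event, every eigenspace of $M$ of dimension at least two contains a nonzero vector with at most $d/30$ nonzero coordinates.*

*Proof.* Let $E$ be a counterexample, with eigenvalue $\lambda$. It is wide, so by (10) we may take a typical $i$ and $u\in E$ with $u_i\ne0$.

The nonzero space $E'=\{v\in E:v_i=0\}$, with coordinate $i$ deleted, lies in $\ker(N-\lambda)$ and is orthogonal to $X$. In fact it equals $\ker(N-\lambda)$. Indeed, extending $v\in\ker(N-\lambda)$ by zero gives $(M-\lambda)v=\alpha e_i$ for some $\alpha$, and pairing with $u$ gives $\alpha=0$. Also $E'$ is wide, since $E$ is a counterexample.

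So for some $i$, the vertex $i$ is typical and $X$ is orthogonal to a wide eigenspace of $N$. Fix $i$ and condition on $N$. By Corollary 8, outside a negligible event, this has probability at most $2ne^{-Ad}$. Sum over $i$ and recall that $A$ is arbitrary. ∎

**Proposition 10.** *For each deterministic $\lambda$, the event that $\ker(M-\lambda)$ is wide is negligible, uniformly in $\lambda$.*

*Proof.* Absorb $\lambda$ into $F$. By (10), it suffices to fix $i$ and consider the event that $i$ is typical and lies in the support of $\ker M$. Writing $N^+$ for the pseudoinverse, this event implies
$$X\in\operatorname{im}N,\qquad X^{\mathsf T}N^+X=F_{ii}.\tag{11}$$

Write $X=f+Y+Z$, where $f$ is deterministic and $Y,Z$ are the parts of the column of $W$ in $I_1,I_2$. Let $\mathcal G(Y,Z)$ be the event that (11) holds and that $Y$ and $Z$ each have at least $np/5$ nonzero coordinates. Let $Y',Z'$ be independent copies of $Y,Z$. Two applications of Cauchy–Schwarz given $N$, followed by Jensen's inequality, yield the decoupling bound of [3]:
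$$\mathbb P(\mathcal G(Y,Z))^4\le\mathbb P\big(\mathcal G(Y,Z)\cap\mathcal G(Y',Z)\cap\mathcal G(Y,Z')\cap\mathcal G(Y',Z')\big).\tag{12}$$

Put $y=Y-Y'$ and $E=\{x:Nx\in\mathbb Ry\}$. On the event on the right of (12), both $y$ and $Z-Z'$ lie in $\operatorname{im}N$. The alternating sum of the four quadratic equations gives $(Z-Z')^{\mathsf T}N^+y=0$. Therefore
$$Z-Z'\perp\ker N+\mathbb RN^+y=E.$$

*Suppose $E$ is wide.* The vector $y$ is independent of $N$. By Corollary 8, outside a negligible event, $E$ contains an $A$-spread vector $v$ depending only on $N$ and $y$. Given $N,Y,Y',Z'$, the probability that $Z\cdot v=Z'\cdot v$ and $|\operatorname{supp}Z|\ge np/5$ is at most $2e^{-Ad}$.

*Suppose $E$ is narrow.* Since $y=NN^+y$, we have $Y\in Y'+N\mathbb R^S$ for some set $S$ of size $s=\lfloor d/30\rfloor$. Fix $N,Y',S$. A point of this affine space is determined by a fixed set of at most $s$ coordinates. Condition on those coordinates of $Y$. At least $np/5-s\ge np/6$ other coordinates must then take prescribed nonzero values, each of probability at most $\min(p,1/2)$. So this case contributes at most
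$$n^{d/30}\min(p,1/2)^{np/6}.$$
This is at most $n^{-d/20}$ if $p\le n^{-1/2}$, and at most $n^{d/30}2^{-\sqrt n/6}$ otherwise. Both bounds are $e^{-\omega(d)}$.

Since $A$ is arbitrary, (12) shows that $\mathcal G(Y,Z)$ is negligible. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

We may assume $\kappa<1/4$ and normalize $\zeta$ as in Section 2. We may also assume $\nu\le1$, since otherwise the bound is trivial. By Lemma 4, outside an event of probability $3e^{15}\nu^2+e^{-\omega(d)}$, no eigenvector has support size in $[2,n/2]$.

Suppose this holds, together with the conclusion of Proposition 9, and let $E$ be an eigenspace of dimension at least two. Then $E$ contains a coordinate vector $e_j$, so its eigenvalue is $F_{jj}$. Its support has at least two elements, hence more than $n/2$. Thus $\ker(M-F_{jj})$ is wide for some $j$, which is negligible by Proposition 10.

For large $n$, the negligible terms total at most $e^{-2d}\le\nu^2+\exp(-n^{1/2-\kappa})$. ∎

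### Proof of Theorem 2

In (a), put $j=2$ and let $F$ be the diagonal part of $M$. We condition on $F$ when applying earlier results. In (b), put $j=3$, let $F=\mathbf 1\mathbf 1^{\mathsf T}-\mathrm{Id}$, and let $-\zeta$ be Bernoulli$(p)$. In that case $G$ is the complement of the given graph.

**Lower bound.** Call $i$ *null* if it is isolated in $G$ and $F_{ii}=0$. Let $\mathcal N$ be the number of null vertices. If $\mathcal N\ge j$, there is a multiple eigenvalue. In (a), each null vertex $i$ gives a kernel vector $e_i$. In (b), each pair of null vertices gives an eigenvector $e_i-e_{i'}$ with eigenvalue $-1$.

Since $np^2\to0$, a given set of fixed size $s$ consists of null vertices with probability $(1+o(1))e^{-snp}$. Hence $\mathbb E\binom{\mathcal N}s=(1+o(1))\nu^s/s!$. Passing to subsequences, assume that $\nu$ tends to $0$, to a positive constant, or to $\infty$. Bonferroni's inequalities, the method of moments and Chebyshev's inequality, respectively, give
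$$\mathbb P(\mathcal N\ge j)=(1+o(1))\,\mathbb P(\operatorname{Poisson}(\nu)\ge j).$$
This proves the lower bound, and the whole theorem when $\nu\to\infty$.

**Upper bound.** Assume $\nu\le K$. It suffices to prove
$$\mathbb P(M\text{ has a multiple eigenvalue},\ \mathcal N<j)=o(\nu^j).\tag{13}$$
Here $d=np$, so negligible events have probability $o(\nu^j)$. Fix $s_0\ge3$. By Lemma 4, the probability of an eigenvector with support size in $(s_0,n/2]$ is at most
$$\nu^j\sum_{s>s_0}\frac{3(15K)^s}{s!}+o(\nu^j).\tag{14}$$

Next, the following event is negligible: for some $S$ with $|S|\le s_0$, an eigenvalue of $M_S$ has a wide eigenspace in $M$. To see this, fix $S$ and condition on $W_S=w$, which fixes the eigenvalues of $M_S$. The conditional law of $M$ is that of $(F+w)+W$ conditioned on $W_S=0$, an event of probability $1-o(1)$. So Proposition 10 applies, and we sum over polynomially many sets $S$.

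Exclude these events and the exceptional event of Proposition 9. An eigenspace $E$ of dimension at least two then contains a nonzero vector supported on a set $S'$ of size at most $s_0$. Its eigenvalue is an eigenvalue of $M_{S'}$, so $E$ is narrow. Hence $S=\operatorname{supp}E$ has size at most $s_0$.

In (b), we may also assume that every set of at most $s_0$ vertices has an outside vertex with no $G$-neighbor in it. Failure has probability at most $n^{s_0}(s_0p)^{n-s_0}$, which is negligible. The eigenvalue equation at such a vertex gives $E\perp\mathbf 1$, and so $|S|\ge3$.

In both cases, then, $j\le|S|\le s_0$. The eigenvalue equations for a vector with support $S$ show that no vertex outside $S$ has exactly one $G$-neighbor in $S$. For a given set of fixed size $s$, this last event has probability
$$\big(1-sp(1-p)^{s-1}\big)^{n-s}=(1+o(1))e^{-snp}.$$
It contains the event that all vertices of $S$ are null, which has the same asymptotic probability. The difference of the two events therefore has probability $o(e^{-snp})$.

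If $\mathcal N<j$, this difference must occur for some $S$. Summing over $j\le|S|\le s_0$ gives $o(\nu^j)$. Letting $s_0\to\infty$ in (14) proves (13). ∎

## References

1. A. Basak and M. Rudelson, *Sharp transition of the invertibility of the adjacency matrices of sparse random graphs*, arXiv:1809.08454.
2. M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe, *The least singular value of a random symmetric matrix*, arXiv:2203.06141.
3. K. Costello, T. Tao and V. Vu, *Random symmetric matrices are almost surely nonsingular*, Duke Math. J. 135 (2006).
4. K. Costello and V. Vu, *The rank of random graphs*, Random Structures Algorithms 33 (2008).
5. H. Finner, *A generalization of Hölder's inequality and some probability inequalities*, Ann. Probab. 20 (1992).
6. J. Kahn, J. Komlós and E. Szemerédi, *On the probability that a random ±1-matrix is singular*, J. Amer. Math. Soc. 8 (1995).
7. H. Kesten, *A sharper form of the Doeblin–Lévy–Kolmogorov–Rogozin inequality for concentration functions*, Math. Scand. 25 (1969).
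8. H. Liang, K. Yu and T. Yu, *Exponential singularity and rank bounds for random symmetric matrices*, arXiv:2610.39424.
9. P. Lopatto and K. Luh, *Tail bounds for gaps between eigenvalues of sparse random matrices*, Electron. J. Probab. 26 (2021).
10. K. Luh and V. Vu, *Sparse random matrices have simple spectrum*, Ann. Inst. Henri Poincaré Probab. Stat. 56 (2020).
11. H. Nguyen, T. Tao and V. Vu, *Random matrices: tail bounds for gaps between eigenvalues*, Probab. Theory Related Fields 167 (2017).
12. M. Shimura, *Eigenvalue degeneracy in sparse random matrices*, arXiv:2601.11105.
13. T. Tao and V. Vu, *Random matrices have simple spectrum*, Combinatorica 37 (2017).
14. R. Vershynin, *Invertibility of symmetric random matrices*, Random Structures Algorithms 44 (2014).
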